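\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{ques}[theo]{Question}
\newtheorem*{thea}{Theorem A}
\newtheorem*{theob}{Theorem B}
\newtheorem*{theoc}{Theorem C}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\title[The overdetermined exterior problem]{Existence and nonexistence for the overdetermined exterior problem for Monge-Amp\`ere and fully nonlinear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study solutions of the Monge-Amp\`ere equation outside a closed set which meet a strictly convex quadratic polynomial tangentially, from one side, along the boundary. The set may be unbounded, and no growth is assumed. We prove that a solution exists exactly when the set is an ellipsoid, a paraboloid, a cylinder over one of these, or a half space. The proof classifies, by their asymptotic behavior, all global solutions of the obstacle problem for every convex, uniformly elliptic $C^1$ operator. This extends the theorem of Eberle, Figalli and Weiss from the Laplacian to fully nonlinear equations.
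\end{abstract}

\maketitle

\section{Introduction}

By the theorem of J\"orgens \cite{J}, Calabi \cite{Ca} and Pogorelov \cite{P}, quadratic polynomials are the only convex classical solutions of
\begin{align*}
\det(D^2v)=1\quad\text{in }\R^n.
\end{align*}
Caffarelli and Li \cite{CL} proved that, for $n\ge3$, a solution defined outside a bounded set is asymptotic to such a polynomial. They also solved the exterior Dirichlet problem when the constant term of the polynomial is large. Li and Lu \cite{LL} then found the exact range of solvability.

\begin{thea}[\cite{CL,LL}]
Let $n\ge3$, let $D\subset\R^n$ be smooth, bounded and strictly convex, and let $\varphi\in C^2(\partial D)$. Fix $b\in\R^n$ and a positive definite matrix $A$ with $\det A=1$. There is a number $C_*$ such that the problem
\begin{align*}
\begin{cases}
\det(D^2v)=1&\text{in }\R^n\setminus\bar D,\\
v=\varphi&\text{on }\partial D,\\
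v(x)-\left(\frac12x^TAx+b\cdot x+c\right)\to0&\text{as }|x|\to\infty
\end{cases}
\end{align*}
has a locally convex solution if and only if $c\ge C_*$.
\end{thea}

For the unit ball, with $\varphi=0$, $A=I$ and $b=0$, the solution at the threshold is $\int_1^{|x|}(s^n-1)^{1/n}ds$; see Wang and Bao \cite{WB}. Its gradient vanishes on the sphere. It therefore solves an overdetermined exterior problem, and its extension by zero is a global solution of an obstacle problem. This formulation remains meaningful when the excluded set is unbounded, a case which the methods of \cite{CL,LL} do not reach.

\begin{ques}\label{q}
Let $q$ be a quadratic polynomial. Outside which closed sets, bounded or not, is there a solution that meets $q$ tangentially from one side? Can all these solutions be listed in terms of their asymptotic behavior? What happens for other elliptic equations?
\end{ques}

By a \emph{solid quadric} we mean a set $\{g\le0\}$, where $g$ is a convex polynomial of degree at most two which changes sign. Such a set is an ellipsoid, a paraboloid, a cylinder over one of these (slabs included), or a half space.

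For the Laplacian, Question \ref{q} is a classical problem of potential theory. Bounded sets were treated by Dive \cite{D}, DiBenedetto and Friedman \cite{DF}, and Friedman and Sakai \cite{FS}, and the plane by Sakai \cite{Sk}. Eberle, Shahgholian and Weiss \cite{ESW} obtained the unbounded case in high dimensions. The complete answer is due to Eberle, Figalli and Weiss.

\begin{theob}[\cite{EFW}]
Let $u\ge0$, $u\not\equiv0$, solve $\Delta u=\chi_{\{u>0\}}$ in $\R^n$. If $\{u=0\}$ has nonempty interior, then it is a solid quadric.
\end{theob}

For the Monge-Amp\`ere equation the answer is known when $q=0$. The bounded case is dual to the classification of solutions with one singular point, see Jin and Xiong \cite{JX}. The unbounded case was settled by Jin, Tu and Xiong \cite{JTX}, following work of Savin \cite{Sa} and of Huang, Tang and Wang \cite{HTW}. See also \cite{JMSTX} for recent developments.

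\begin{theoc}[\cite{JX,JTX}]
Let $v\ge0$, $v\not\equiv0$, be a convex solution of $\det(D^2v)=\chi_{\{v>0\}}$ in $\R^n$. If $\{v=0\}$ has nonempty interior, then it is an ellipsoid or a paraboloid.
\end{theoc}

Theorem B rests on the Newtonian potential, and Theorem C on affine invariance. When $q$ is strictly convex, which is the setting of the obstacle problem of Lee \cite{L2}, neither is available. Our first theorem answers Question \ref{q} in this case.

\begin{theo}\label{thm:MA}
Let $n\ge2$, and let $q$ be a quadratic polynomial with $D^2q>0$ and $\det(D^2q)<1$. Let $K\ne\R^n$ be a closed set with nonempty interior. There is a convex function $v\in C^1(\R^n)\cap C^2(\R^n\setminus K)$ satisfying
\begin{align}\label{MA}
\begin{cases}
\det(D^2v)=1&\text{in }\R^n\setminus K,\\
v>q&\text{in }\R^n\setminus K,\\
v=q&\text{on }K
\end{cases}
\end{align}
if and only if $K$ is a solid quadric. In that case $v$ is unique. The same holds when $\det(D^2q)>1$ and the condition $v>q$ is replaced by $v<q$.
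\end{theo}

We deduce this from a classification for general operators. Let $F$ be a convex or concave function of symmetric $n\times n$ matrices, $n\geq 2$, and put
\begin{align*}
\Sigma=\{A\ge0: F(A)=1\}.
\end{align*}
We assume that $F$ is $C^1$ in a neighborhood of $\Sigma$, and that for some $0<\lambda\le\Lambda$,
\begin{align}\label{ell}
F(0)=0,\qquad \lambda\tr N\le F(M+N)-F(M)\le\Lambda\tr N\quad\text{whenever }N\ge0.
\end{align}
A \emph{global solution} is a function $u\in C^{1,1}_{loc}(\R^n)$ such that
\begin{align}\label{obs}
u\ge0,\qquad F(D^2u)=\chi_{\{u>0\}}\quad\text{a.e.},
\end{align}
and whose \emph{contact set} $K=\{u=0\}$ is neither empty nor $\R^n$. If $u$ is a global solution, so is
\begin{align*}
u_{\mu,y}(x)=\mu^2u\left(\frac{x-y}{\mu}\right),\qquad \mu>0,\quad y\in\R^n.
\end{align*}

Suppose that $u$ is convex. If $K$ has empty interior, then $u$ is a quadratic polynomial by the Evans-Krylov estimate. If $K$ is a half space, then $u$ is an explicit multiple of $\dist(\cdot,K)^2$. We call all other convex global solutions \emph{nontrivial}. We write $q_A(x)=\frac12x^TAx$, and we denote by $\cC$ the recession cone of $K$, that is, the set of vectors $z$ with $K+z\subset K$.

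\begin{theo}\label{thm:F}
Let $F$ be as above.
\begin{enumerate}
\item[(i)] For every nontrivial solution $u$ there is $A\in\Sigma$ such that
\begin{align}\label{asy}
u(x)=q_A(x)+O(|x|^{2-\delta})\quad\text{as }|x|\to\infty,
\end{align}
where $\delta=\delta(n,\lambda,\Lambda)\in(0,1)$. The cone $\cC$ is either $\ker A$ or a closed half space of $\ker A$.
\item[(ii)] If two nontrivial solutions $u$ and $\tilde u$ have the same pair $(A,\cC)$, then $u=\tilde u_{\mu,y}$ for some $\mu$ and $y$.
\item[(iii)] If $F$ is convex, then every global solution is convex, and every pair $(A,\cC)$ allowed by {\rm(i)} occurs.
\end{enumerate}
\end{theo}

The closest earlier result is that of Eberle and Yu \cite{EY}, who classified the solutions with \emph{compact} contact set for convex operators in dimensions $n\ge3$. To our knowledge, unbounded contact sets had not been classified for nonlinear uniformly elliptic operators. For the local theory of \eqref{obs} we refer to \cite{L1,FSh,SY}.

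Quadrics appear because of an algebraic property shared by the Laplacian and the determinant.

\begin{theo}\label{thm:P}
Let $F$ be as above. Suppose there is a linear combination $P(M)$ of the minors of $M$, constant term allowed, such that
\begin{align}\label{P}
P=0\ \text{ on }\Sigma,\qquad P\ne0\ \text{ on }\{M\ge0: F(M)<1\}.
\end{align}
Then a set with nonempty interior is the contact set of a convex global solution if and only if it is a solid quadric. The solution is determined by its contact set.
\end{theo}

The main contribution of these results is the treatment of unbounded contact sets without linearity and without symmetry. We use no potential representation and no monotonicity formula. We also do not need the precise expansion of $u$ at infinity, whose form depends on the dimension. Taking $F(M)=\tr M$ gives a short new proof of Theorem B.

The paper is organized as follows. In Section 2 we prove Theorem \ref{thm:F}. Lemma \ref{lem:thin} shows that a contact set which is thin at one scale becomes thinner at a power rate, and this gives \eqref{asy}. Lemma \ref{lem:limit} describes the difference of two solutions at large scales. For uniqueness, we translate and dilate one solution until it agrees with the other to first order at a single distant point. Their difference must then either vanish or grow faster than \eqref{asy} allows. Comparison with a solution having the same asymptotics is also the strategy of \cite{ESW,EFW,EY}, and the selection of scales in Lemma \ref{lem:limit} goes back to Simon \cite{Si}.

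In Section 3 we construct a solution for each solid quadric and prove Theorems \ref{thm:P} and \ref{thm:MA}. In Section 4 we treat Hessian equations. Two auxiliary estimates are proved in the Appendix.

\section{Fully nonlinear equations}

In this section we prove Theorem \ref{thm:F}. Constants that depend only on $n,\lambda,\Lambda$ are called universal. We write $\mathcal M^\pm$ for the Pucci operators, and say that $h$ is of class $S$ if $\mathcal M^-(D^2h)\le0\le\mathcal M^+(D^2h)$ in the viscosity sense. We use the Harnack inequality, the local maximum principle, the Alexandrov-Bakelman-Pucci estimate and the Evans-Krylov estimate as in \cite{CC}.

We recall some standard properties of a global solution $u$. The Harnack inequality at points of $K$ and the Evans-Krylov estimate outside $K$ give
\begin{align}\label{C11}
u\le C\dist(\cdot,K)^2,\qquad |D^2u|\le C\quad\text{a.e.}
\end{align}
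Comparison with $|x-x_0|^2/(4n\Lambda)$ gives
\begin{align}\label{nondeg}
\sup_{B_r(x_0)}u\ge cr^2\quad\text{for }x_0\in\overline{\{u>0\}},\ r>0.
\end{align}
These estimates also hold locally, and \eqref{obs} is preserved under locally uniform limits. Directional derivatives of $u$ are of class $S$ outside $K$.

Let $\phi=u-\tilde u$ be the difference of two solutions. In $\{\phi>0\}$ we have $u>0$, so $F(D^2u)=1\ge F(D^2\tilde u)$ there. By this and the symmetric statement,
\begin{align}\label{sub}
\phi^+,\ \phi^-\text{ and }|\phi|\text{ are subsolutions of }\mathcal M^+.
\end{align}
Moreover, $\phi^+=0$ on $K$, and $\phi^-=0$ on the contact set $\tilde K$ of $\tilde u$.

Finally, a convex solution is nonincreasing in the directions of $\cC$. In particular it is invariant along every line contained in $K$.

The first lemma is well known. We include Caffarelli's argument \cite{C3} for completeness.

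\begin{lemm}\label{lem:convex}
If $F$ is convex, then every global solution is convex.
\end{lemm}

\begin{proof}
Suppose that $\inf_{\R^n\setminus K}u_{ee}=-m<0$ for a unit vector $e$. Take a minimizing sequence $x_j$, and put $d_j=\dist(x_j,K)$. By \eqref{C11}, a subsequence of $d_j^{-2}u(x_j+d_jx)$ converges to a function $U\ge0$ of class $C^{1,1}$. The convergence is in $C^2_{loc}$ in the set $B_1\cup\{U>0\}$, where $F(D^2U)=1$.

Since $F$ is convex, $U_{ee}$ is a supersolution of $\mathcal M^-$ in this set, and it attains its minimum $-m$ at $0$. So $U_{ee}=-m$ in the component containing $0$. Let $I$ be the maximal interval of $\R e$ through $0$ in that component. On $I$ the function $U$ is a nonnegative, strictly concave parabola, so $I$ is bounded. At both ends $U=0$, and hence $\nabla U=0$. This contradicts strict concavity.
\end{proof}

We now show that thin contact sets become thinner. When $0\in\partial K$, define
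\begin{align*}
\vartheta(r)=\min_{|\theta|=1}\ \max_{x\in K\cap\bar B_r}\frac{|x\cdot\theta|}{r}.
\end{align*}
For convex $K$ this is a continuous function of $r>0$. If $\vartheta(r)\ge\varepsilon$, then $K\cap\bar B_r$ contains a ball of radius $c(n)\varepsilon r$, by John's lemma.

\begin{lemm}\label{lem:thin}
There are universal constants $\varepsilon_0,\delta\in(0,1)$ and $C$ with the following properties. Let $u$ be a convex global solution with $0\in\partial K$.
\begin{enumerate}
\item[(a)] If $\vartheta(1)\le\varepsilon_0$, then there is $A\in\Sigma$ such that, for all $R\ge1$,
\begin{align*}
|K\cap B_R|\le CR^{n-\delta},\qquad \sup_{B_R}|u-q_A|\le CR^{2-\delta}.
\end{align*}
\item[(b)] If $\vartheta(r)>\varepsilon_0$ for all $r>0$, then $K$ is a half space.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) We will fix $\varepsilon_0\le1/8$ below. Choose $\theta$ realizing $\vartheta(1)$. By convexity, $K$ does not meet the two convex sets
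\begin{align*}
V_\pm=\{x:\pm x\cdot\theta>\varepsilon_0\max(1,|x|)\}.
\end{align*}
Let $B_\rho(z)\subset K\cap B_R$. We claim that $\rho\le CR^{1-\delta}$. Put $s=R/\rho\ge1$. We may assume that $\rho\ge20s$, since otherwise $\rho\le\sqrt{20R}$.

Let $x'$ denote the projection of $x$ onto $\theta^\perp$, and let $K'$ be the projection of $K$. The length of the chord of $K$ over a point of $K'$ is a concave function on $K'$. It is less than $1$ at the origin and at least $2\rho$ at $z'$. If $-z'/\rho$ belonged to $K'$, its value at the origin would be at least $2\rho/(1+\rho)\ge1$. Hence $-z'/\rho\notin K'$, and there is a unit vector $\nu\perp\theta$ such that
\begin{align*}
K\subset\{x\cdot\nu\ge-s\}.
\end{align*}

Let $h=-z\cdot\nabla u$. For $|y|\le\rho$, convexity gives $0=u(z+y)\ge\nabla u(x)\cdot(z+y-x)$. Maximizing over $y$, and using \eqref{C11}, we obtain
\begin{align}\label{h}
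(\rho-|x|)\,|\nabla u(x)|\le h(x)\le CR|x|.
\end{align}
In particular $h\ge0$ in $B_\rho$.

By \eqref{nondeg} and convexity, $|\nabla u|\ge c\rho$ at some point of $\bar B_{\rho/8}$. By \eqref{C11}, a bound of the same form holds in a ball of radius $c_1\rho$ about that point, where $c_1\le1/8$ is universal. Thus there is $x_1\in B_{\rho/4}$ with
\begin{align*}
|x_1\cdot\theta|\ge c_1\rho/2,\qquad h(x_1)\ge c\rho^2.
\end{align*}
We fix $\varepsilon_0=c_1$. After changing the sign of $\theta$ if necessary, $x_1$ lies in $V_+$, at distance at least $c\rho$ from its boundary.

Let $x_*=4s\theta-s\nu$, and let $G$ be the cone of Lemma \ref{lem:cone} with $\eta=1/2$. Then
\begin{align*}
x_*+G\subset\{x\cdot\nu<-s\}\cup V_+,
\end{align*}
so $x_*+G$ does not meet $K$. Also $B_{\rho/4}(x_*)\subset B_{\rho/2}$. The Harnack inequality in $V_+$, Lemma \ref{lem:cone} and \eqref{h} now give
\begin{align*}
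c\rho^2\le h(x_1)\le Ch\left(x_*+\frac\rho8\theta\right)\le C\left(\frac\rho s\right)^{1-\beta}h(x_*-s\nu)\le C\left(\frac\rho s\right)^{1-\beta}Rs.
\end{align*}
Since $s=R/\rho$, this says that $\rho^{1+2\beta}\le CR^{1+\beta}$. The claim follows.

A convex subset of $B_R$ with inradius $\rho$ has volume at most $C\rho R^{n-1}$, so the first estimate in (a) holds. For the second, apply Lemma \ref{lem:asy} in balls whose radii tend to infinity, take a convergent subsequence of the resulting matrices, and decrease $\delta$. The limit $A$ satisfies $F(A)=1$, and $A\ge0$ because $u\ge0$.

(b) Each set $r^{-1}(K\cap\bar B_r)$ contains a ball of fixed radius. Letting $r\to\infty$, we find a ball $B_c(z)\subset\cC$. Then $h=-z\cdot\nabla u\ge0$ in $\R^n$. Monotonicity along $\cC$ and \eqref{nondeg} give $u(-Rz)\ge\sup_{B_{cR}}u\ge c'R^2$. By convexity,
\begin{align}\label{lin}
h(-Rz)\ge c'R\quad\text{for all }R>0.
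\end{align}

Suppose that $K$ is not a half space. Then it has supporting half spaces with different inner normals $\nu$ and $\nu'$. These are not opposite, since $\cC$ has interior points. Choose a unit vector $\theta\perp\nu$ with $\theta\cdot\nu'<0$. For small $\eta$, the complement of $K$ contains a translate of the cone $G$ of Lemma \ref{lem:cone}. Since $z\cdot\nu\ge c$, that lemma and the Harnack inequality give $h(-Rz)=O(R^{1-\beta})$. This contradicts \eqref{lin}.
\end{proof}

After a translation and a dilation, Lemma \ref{lem:thin} gives \eqref{asy} for every nontrivial solution. It follows that $\cC\subset\ker A$. Interpolation between \eqref{asy} and \eqref{C11} gives
\begin{align}\label{grad}
\nabla u(x)=Ax+O(|x|^{1-\delta/2}).
\end{align}

We next study differences of solutions. Fix $A\in\Sigma$ and a closed convex cone $\cC\subset\ker A$ which contains no line. Choose linear coordinates in which the operator $F_{ij}(A)\partial_{ij}$ is the Laplacian. Let $\omega_1,\omega_2,\dots$ be the Dirichlet eigenfunctions of the connected set $\mathbb S^{n-1}\setminus\cC$. Write their eigenvalues as $\gamma_i(\gamma_i+n-2)$, with $0\le\gamma_1<\gamma_2\le\cdots$. For $k=1,2$, put
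\begin{align*}
\cH_k=\operatorname{span}\{r^{\gamma_i}\omega_i:\gamma_i<k\},
\end{align*}
regarded as a space of functions of the original variables. We need three facts.
\begin{enumerate}
\item[(H1)] Every nonzero element of $\cH_1$ is homogeneous of degree $\gamma_1$ and has no zero outside $\cC$. Indeed $\omega_1$ has no zero, and $\gamma_2\ge1$ by comparison with the whole sphere.
\item[(H2)] If $\dim\cC\le n-2$, then $\cH_2$ consists of the affine functions, since $\cC$ has zero capacity.
\item[(H3)] If $\cC=\{te:t\ge0\}$ is a ray, then an element of $\cH_2$ whose value and gradient vanish at $-e$ is zero.
\end{enumerate}
For $n\ge3$, (H3) follows from (H2). For $n=2$, measure the polar angle $\alpha\in(0,2\pi)$ from the ray. An element of $\cH_2$ has the form $\sum_{i=1}^3c_ir^{i/2}\sin(i\alpha/2)$. At $\alpha=\pi$ it equals $c_1r^{1/2}-c_3r^{3/2}$, and its angular derivative is $-c_2r$. This proves (H3).

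\begin{lemm}\label{lem:limit}
Let $u,\tilde u$ be nontrivial solutions which vanish at $0$ and have the same pair $(A,\cC)$, where $\cC$ contains no line. Let $R_j,\tilde R_j\to\infty$ and $y_j,\tilde y_j\to0$, and put
\begin{align*}
u_j(x)=\frac{u(R_j(x+y_j))}{R_j^2},\qquad \tilde u_j(x)=\frac{\tilde u(\tilde R_j(x+\tilde y_j))}{\tilde R_j^2},\qquad \phi_j=u_j-\tilde u_j.
\end{align*}
Let $k\in\{1,2\}$ and $\sigma\in(0,1)$. Suppose that, for each $j$, $\phi_j\not\equiv0$ and $\phi_j=O(|x|^{k-\sigma})$ at infinity. Then, along a subsequence, positive multiples of $\phi_j$ converge in $C^1_{loc}(\R^n\setminus\cC)$ to a nonzero element of $\cH_k$.
\end{lemm}

\begin{proof}
Choose $\gamma\in(k-\sigma,k)$ different from all the $\gamma_i$. The function $r^{-\gamma}\sup_{B_r}|\phi_j|$ tends to zero at infinity, so it attains a positive maximum over $[1,\infty)$ at some $r_j$. Put
\begin{align*}
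\psi_j(x)=\frac{\phi_j(r_jx)}{\sup_{B_{r_j}}|\phi_j|}.
\end{align*}
Then
\begin{align}\label{growth}
\sup_{B_1}|\psi_j|=1,\qquad \sup_{B_t}|\psi_j|\le t^\gamma\quad\text{for }t\ge1/r_j.
\end{align}

By \eqref{asy}, the solutions $r_j^{-2}u_j(r_jx)$ and $r_j^{-2}\tilde u_j(r_jx)$ converge locally uniformly to $q_A$. Their contact sets eventually avoid any compact subset of $\R^n\setminus\cC$. On such a subset their Hessians converge uniformly to $A$, by the Evans-Krylov estimate. Hence $\psi_j$ solves there a linear equation whose coefficients converge uniformly to $F_{ij}(A)$. By the $W^{2,p}$ estimates, a subsequence converges in $C^1_{loc}(\R^n\setminus\cC)$ to a locally bounded solution $\psi$ of $F_{ij}(A)\psi_{ij}=0$.

By \eqref{sub} and the local maximum principle, $1\le C\|\psi_j\|_{L^1(B_2)}$. Since $\cC$ has measure zero, dominated convergence gives $\psi\not\equiv0$.

Suppose that $\dim\cC=n-1$. The subsolution $\psi_j^+$ vanishes on $\cC-y_j/r_j$, and $\psi_j^-$ vanishes on $\cC-\tilde y_j/r_j$. Near a relative interior point of $\cC$ these sets are flat discs. The usual barrier on each side of a disc bounds the subsolution by a constant times the distance to the disc. So $\psi$ tends to zero on the relative interior of $\cC$.

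The rest of $\cC$ has dimension at most $n-2$, and so does all of $\cC$ in the other cases. Such a set has zero capacity. Since $\psi$ is locally bounded, it therefore belongs to $H^1_{loc}$ and vanishes on $\cC$ outside a set of zero capacity. We may now expand $\psi$ in the eigenfunctions $\omega_i$. Boundedness at the origin and \eqref{growth} leave only
\begin{align*}
\psi=\sum_{\gamma_i<\gamma}c_ir^{\gamma_i}\omega_i\in\cH_k.
\end{align*}

If $r_j\to\infty$ along a subsequence, then \eqref{growth} gives $|\psi(x)|\le|x|^\gamma$ near the origin. This forces all $c_i$ to vanish, which is impossible. Thus we may assume that $r_j\to r_\infty<\infty$. The required limit is $\psi(\cdot/r_\infty)$.
\end{proof}

The case $k=1$ determines the recession cone.

\begin{lemm}\label{lem:kernel}
Let $u$ be a nontrivial solution whose contact set contains no line. Then either $A>0$ and $K$ is compact, or $\ker A$ is a line and $\cC$ is one of its two rays.
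\end{lemm}

\begin{proof}
We may assume that $0\in K$. For a unit vector $e\in\ker A$, put
\begin{align*}
\phi^e(x)=u(x+e)-u(x-e).
\end{align*}
This is not identically zero, since $K$ contains no line. By \eqref{grad}, $\phi^e=O(|x|^{1-\delta/2})$. Lemma \ref{lem:limit} with $k=1$, together with (H1), shows that there are no sequences with
\begin{align}\label{zero}
\phi^{e_j}(R_jx_j)=0,\qquad R_j\to\infty,\qquad x_j\to x_\infty\notin\cC.
\end{align}

Suppose that $\dim\ker A\ge2$, and fix $x_\infty\notin\ker A$. The map $e\mapsto\phi^e(Rx_\infty)$ is odd and continuous on the connected unit sphere of $\ker A$. It has a zero for every $R$, which gives \eqref{zero}.

Suppose next that $\ker A=\R e$ and $K$ is bounded. Then $\phi^e(Re)>0>\phi^e(-Re)$ for large $R$, so $\phi^e$ has a zero on $\partial B_R$. Since $\cC=\{0\}$, we again obtain \eqref{zero}.

As $\cC\subset\ker A$, and $\cC\ne\{0\}$ exactly when $K$ is unbounded, only the two stated cases remain.
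\end{proof}

The case $k=2$ gives uniqueness.

\begin{lemm}\label{lem:unique}
Let $u,\tilde u$ be nontrivial solutions with the same pair $(A,\cC)$, where $\cC$ contains no line. Then $u=\tilde u_{\mu,y}$ for some $\mu$ and $y$.
\end{lemm}

\begin{proof}
We may assume that both solutions vanish at $0$. Suppose that none of the differences $u-\tilde u_{\mu,y}$ is identically zero. By \eqref{asy}, each of them is $O(|x|^{2-\delta})$.

\emph{Case 1: $A>0$.} Choose $0<\mu_1<\mu_2$ such that
\begin{align}\label{diam}
\mu_1\diam\tilde K<\diam K<\mu_2\diam\tilde K.
\end{align}
Fix a unit vector $e$. The convex function $\tilde u$ satisfies \eqref{grad}, and $D^2\tilde u\to A$ at infinity. So for large $R$ and $\mu\in[\mu_1,\mu_2]$ there is a unique $y=y(R,\mu)$ with
\begin{align*}
\nabla\tilde u_{\mu,y}(Re)=\nabla u(Re).
\end{align*}
It depends continuously on $\mu$, and $y=o(R)$ uniformly in $\mu$. Put $\phi_{R,\mu}=u-\tilde u_{\mu,y}$.

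Take any sequences $R_j\to\infty$ and $\mu_j\in[\mu_1,\mu_2]$, and apply Lemma \ref{lem:limit} to $R_j^{-2}\phi_{R_j,\mu_j}(R_jx)$. By (H2), the limit is a nonzero affine function. Its gradient vanishes at $e$, so it is a nonzero constant. Consequently, for large $R$, none of the functions $\phi_{R,\mu}$ has a zero on $\partial B_R$.

By connectedness, they all have the same sign on $\partial B_R$. If this sign is positive, \eqref{sub} gives $u\ge\tilde u_{\mu_1,y}$ in $B_R$, and so $K\subset y+\mu_1\tilde K$. If it is negative, we obtain in the same way $y+\mu_2\tilde K\subset K$. Both inclusions contradict \eqref{diam}.

\emph{Case 2: $\ker A=\R e_n$ and $\cC=\{te_n:t\ge0\}$.} For $R\ge0$, let
\begin{align*}
m(R)=\min_{\{x_n=-R\}}u,
\end{align*}
and let $\xi(R)$ be a point where the minimum is attained. The function $m$ is convex and $C^1$, with $m(0)=0$ and $m\geq0$, and
\begin{align*}
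\nabla u(\xi(R))=-m'(R)e_n.
\end{align*}
The set $K\cap\{x_n\le0\}$ has no recession direction, so it is compact. Hence $m$ and $m'$ are positive for large $R$. By \eqref{asy},
\begin{align*}
m(R)=o(R^2),\qquad \xi(R)/R\to-e_n.
\end{align*}

Put $\phi=u(\cdot-e_n)-u$. By convexity,
\begin{align*}
\phi(\xi(R)+e_n)\le m'(R)\le\phi(\xi(R)).
\end{align*}
Apply Lemma \ref{lem:limit} with $k=1$ to the rescalings of $\phi$, along an arbitrary sequence of scales. By (H1), we obtain $m'(tR)/m'(R)\to t^{\gamma_1}$ for every $t>0$. Since $m'$ is nonnegative and nondecreasing, dominated convergence yields
\begin{align}\label{reg}
\frac{m(R)}{Rm'(R)}=\int_0^1\frac{m'(tR)}{m'(R)}\,dt\longrightarrow\frac1{1+\gamma_1}.
\end{align}
In particular, the continuous function $(m')^2/m$ is positive for large $R$ and tends to zero. The same statements hold for the functions $\tilde m$ and $\tilde\xi$ associated with $\tilde u$, with the same $\gamma_1$.

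We can therefore choose $R_j,\tilde R_j\to\infty$ such that
\begin{align*}
\frac{m'(R_j)^2}{m(R_j)}=\frac{\tilde m'(\tilde R_j)^2}{\tilde m(\tilde R_j)}.
\end{align*}
Define
\begin{align*}
\mu_j=\frac{m'(R_j)}{\tilde m'(\tilde R_j)},\qquad y_j=\xi(R_j)-\mu_j\tilde\xi(\tilde R_j).
\end{align*}
Then $u$ and $\tilde u_{\mu_j,y_j}$ have the same value and the same gradient at $\xi(R_j)$. By \eqref{reg}, $\mu_j\tilde R_j/R_j\to1$. Hence $R_j/\mu_j\to\infty$ and $y_j=o(R_j)$.

Lemma \ref{lem:limit} thus applies to $R_j^{-2}(u-\tilde u_{\mu_j,y_j})(R_jx)$, with $k=2$. It produces a nonzero element of $\cH_2$ whose value and gradient vanish at $-e_n$. This contradicts (H3).
\end{proof}

It remains to prove existence.

\begin{lemm}\label{lem:exist}
Let $F$ be convex and $A\in\Sigma$. If $A>0$, there is a nontrivial solution with pair $(A,\{0\})$. If $\ker A=\R e_n$, there is one with pair $(A,\{te_n:t\ge0\})$.
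\end{lemm}

\begin{proof}
Let $A>0$. For small $c>0$, let $u_c$ be the solution of \eqref{obs} in $B_1$ with boundary values $q_A-c$; see \cite{L1,SY}. By comparison,
\begin{align*}
q_A-c\le u_c\le q_A.
\end{align*}
So its contact set $K_c$ lies in $\{q_A\le c\}$. It has positive measure, for otherwise $u_c=q_A-c$, which is negative at $0$.

Let $d_c=\diam K_c$, and let $x_c$ be an endpoint of a diameter of $K_c$. Consider
\begin{align*}
U_c(x)=d_c^{-2}u_c(x_c+d_cx)\quad\text{in }B_R,\qquad R=\frac1{2d_c}.
\end{align*}
We have $U_c\le C|x|^2$. The contact set of $U_c$ lies in $\bar B_1$, and contains $0$ and a point of $\partial B_1$. Thus Lemma \ref{lem:asy} applies. The matrix $A_R$ in that lemma tends to $A$ as $c\to0$, by the Evans-Krylov estimate and the bound $|u_c-q_A|\le c$.

A subsequence of $U_c$ converges to a global solution $u$ satisfying \eqref{asy}. It is convex by Lemma \ref{lem:convex}, and its contact set is compact since $A>0$. It has two zeros, so it is not a quadratic polynomial with Hessian $A$. Hence it is nontrivial.

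Now let $\ker A=\R e_n$. Choose positive definite $A_j\in\Sigma$ with $A_j\to A$, and let $u_j$ be the solutions just constructed. Translate them so that $0\in K_j\subset\{x_n\ge0\}$.

The function $\vartheta_j(r)$ associated with $K_j$ tends to zero as $r\to\infty$. It exceeds $\varepsilon_0$ for small $r$. Otherwise Lemma \ref{lem:thin}(a), rescaled, would give $|K_j\cap B_1|\le Cr^\delta$ for arbitrarily small $r$. So after a dilation we may assume that $\vartheta_j(1)=\varepsilon_0$. Then $K_j\cap\bar B_1$ contains a ball of fixed radius, and
\begin{align*}
\sup_{B_R}|u_j-q_{A_j}|\le CR^{2-\delta}\quad\text{for }R\ge1,
\end{align*}
with $C$ independent of $j$.

A subsequence converges to a convex global solution $u$ which satisfies \eqref{asy} and whose contact set $K$ has nonempty interior. By \eqref{nondeg}, $K$ contains no ball in $\{x_n<0\}$. Hence $K\subset\{x_n\ge0\}$. Since $\cC\subset\R e_n$, the solution is nontrivial and $K$ contains no line. Lemma \ref{lem:kernel} gives $\cC=\{te_n:t\ge0\}$.
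\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:F}]
We have already obtained \eqref{asy}. Let $L=\cC\cap(-\cC)$. The solution is invariant under $L$. Its restriction to $L^\perp$ is a nontrivial solution for the restriction of $F$, which satisfies the same hypotheses, and its contact set contains no line.

If $\dim L^\perp=1$, that contact set is a bounded interval, and $u$ is the multiple of $\dist(\cdot,K)^2$ prescribed by the equation. In this case (i) and (ii) are immediate. If $\dim L^\perp\ge2$, they follow from Lemmas \ref{lem:kernel} and \ref{lem:unique}.

The first assertion in (iii) is Lemma \ref{lem:convex}. Given a pair $(A,\cC)$, define $L$ as above. Use Lemma \ref{lem:exist} on $L^\perp$, or the explicit solution if $\dim L^\perp=1$, and extend the solution so that it is invariant under $L$.
\end{proof}

\section{Monge-Amp\`ere equation}

In this section we prove Theorems \ref{thm:P} and \ref{thm:MA}. We first construct solutions as envelopes of one-parameter families of quadratic polynomials. For the Laplacian, formula \eqref{U} below is Dirichlet's formula for the potential of an ellipsoid. For special Lagrangian submanifolds, the related method of evolving quadrics is due to Lawlor \cite{La} and Joyce \cite{Jo}.

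Assume \eqref{P}. Minors are affine in rank-one directions, so
\begin{align*}
P(M+\xi\otimes\xi)=P(M)+\xi^TP'(M)\xi,
\end{align*}
where $P'(M)$ is the symmetric gradient of $P$. For $M\ge0$ with $F(M)<1$, put
\begin{align*}
d(M)=1-F(M),\qquad H(M)=-\frac{d(M)}{P(M)}P'(M).
\end{align*}
Given a unit vector $\xi$, there is a unique $t>0$ with $M+t\,\xi\otimes\xi\in\Sigma$. By \eqref{ell}, $d/\Lambda\le t\le d/\lambda$. Since $P$ vanishes on $\Sigma$, we have $\xi^TH\xi=d/t$. Therefore
\begin{align}\label{H}
\lambda I\le H(M)\le\Lambda I,\qquad M+d(M)\frac{\xi\otimes\xi}{\xi^TH(M)\xi}\in\Sigma\quad\text{for all }\xi\ne0.
\end{align}

Let $\mathcal D=\{E\ge0:\tr E=1\}$. For $E\in\mathcal D$, consider the system
\begin{align}\label{ode}
A'=d(A)\,E_T,\qquad T'=H(A),\qquad A(0)=T(0)=0,
\end{align}
where
\begin{align*}
E_T=E^{1/2}\left(I+2E^{1/2}TE^{1/2}\right)^{-1}E^{1/2}.
\end{align*}
Its right hand side is locally Lipschitz.

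\begin{lemm}\label{lem:ode}
The solution of \eqref{ode} exists for all $s\ge0$, and $d(A(s))>0$. As $s\to\infty$, $A(s)$ increases to a matrix $A_E\in\Sigma$ with $\ker A_E=\ker E$. The map $E\mapsto A_E$ takes $\mathcal D$ onto $\Sigma$.
\end{lemm}

\begin{proof}
As long as $d(A)>0$, the matrix $A$ is nondecreasing, and $\lambda sI\le T\le\Lambda sI$. Hence
\begin{align*}
\frac{E}{1+2\Lambda s}\le E_T\le E.
\end{align*}
By \eqref{ell}, the function $d(s)=d(A(s))$ satisfies, almost everywhere,
\begin{align*}
-\Lambda d\le d'\le-\frac{\lambda d}{1+2\Lambda s}.
\end{align*}
So $d$ stays positive, the solution is global, and $d(s)\le(1+2\Lambda s)^{-\lambda/(2\Lambda)}$. It follows that $A(s)$ increases to some $A_E\in\Sigma$, with the same kernel as $E$. Moreover $\lambda\tr(A_E-A(s))\le d(s)$. The convergence is therefore uniform in $E$, and $A_E$ is continuous in $E$.

As in the linear case \cite{D,DF}, surjectivity is topological. The map $\Phi(E)=A_E/\tr A_E$ sends the compact convex set $\mathcal D$ into itself and preserves kernels. So does $(1-t)\Phi+t\,\mathrm{id}$ for $0\le t\le1$. The relative boundary of $\mathcal D$ consists of its singular matrices, so this homotopy maps the boundary into itself. Thus $\Phi$ has degree one at interior points, and by compactness it is onto. Each ray of nonnegative matrices meets $\Sigma$ exactly once, which completes the proof.
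\end{proof}

Let $K$ be a solid quadric other than a half space. There is a unique convex quadratic polynomial $g$ with $K=\{g\le0\}$ and $E=D^2g\in\mathcal D$. With $A(s)$, $T(s)$ and $d(s)$ as above, define $g_0=g$ and
\begin{align}
g_s(x)&=\min_y\left(g(y)+\frac14(x-y)^TT(s)^{-1}(x-y)\right),\qquad s>0,\notag\\
U_K(x)&=\int_0^\infty d(s)\max\{g_s(x),0\}\,ds.\label{U}
\end{align}

\begin{lemm}\label{lem:U}
The function $U_K$ is a nontrivial solution with contact set $K$, and its matrix in \eqref{asy} is $A_E$. It is $C^2$ outside $K$. Moreover, $(U_K)_{\mu,y}=U_{y+\mu K}$.
\end{lemm}

\begin{proof}
Each $g_s$ is a convex quadratic polynomial with Hessian $E_{T(s)}$, and $\inf g_s=\inf g<0$. Differentiating the minimum gives
\begin{align}\label{HJ}
\partial_sg_s=-\nabla g_s^T\,H(A(s))\,\nabla g_s.
\end{align}
Also $g_s(x)\to\inf g$ as $s\to\infty$. Hence $U_K$ is finite and convex, and it vanishes exactly on $K$.

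The gradient of $g_s$ does not vanish on $\{g_s=0\}$. By \eqref{HJ}, each $x\notin K$ therefore lies on exactly one of these surfaces, with parameter $s(x)>0$. The function $s(x)$ is $C^1$, it tends to zero at $\partial K$, and
\begin{align*}
\nabla s=\frac{\xi}{\xi^TH\xi},\qquad \xi=\nabla g_s(x)\big|_{s=s(x)}.
\end{align*}
Outside $K$ we thus have, with $s=s(x)$,
\begin{align*}
\nabla U_K=\int_0^{s}d(t)\nabla g_t\,dt,\qquad D^2U_K=A(s)+d(s)\frac{\xi\otimes\xi}{\xi^TH(A(s))\xi}.
\end{align*}
By \eqref{H}, $D^2U_K\in\Sigma$. Since $\Sigma$ is bounded and $\nabla U_K$ tends to zero at $\partial K$, the function $U_K$ is $C^{1,1}$. So it is a nontrivial solution.

Let $\hat A$ be its matrix in \eqref{asy}. For every $s$ we have $U_K\ge\int_0^sd(t)g_t\,dt$, and the right hand side is a quadratic polynomial with Hessian $A(s)$. Hence $\hat A\ge A_E$. Both matrices lie in $\Sigma$, so \eqref{ell} gives $\hat A=A_E$.

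Finally, replacing $g$ by $g_{\mu,y}=\mu^2g((\cdot-y)/\mu)$ leaves $E$ unchanged and transforms every $g_s$ in the same way. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:P}]
A half space is the contact set of exactly one convex solution. Every other solid quadric is a contact set by Lemma \ref{lem:U}.

Conversely, let $u$ be a nontrivial solution with pair $(A,\cC)$. By Lemma \ref{lem:ode}, $A=A_E$ for some $E\in\mathcal D$ with $\ker E=\ker A$. By Theorem \ref{thm:F}(i) there are two cases. If $\cC=\ker A$, let $K_0=\{q_E\le1\}$. If $\cC=\{x\in\ker A:x\cdot e\ge0\}$ with $0\ne e\in\ker A$, let $K_0=\{q_E(x)\le e\cdot x\}$.

In both cases $U_{K_0}$ has the pair $(A,\cC)$. By Theorem \ref{thm:F}(ii) and Lemma \ref{lem:U}, $u=U_{y+\mu K_0}$ for some $\mu$ and $y$. Thus the contact set $K$ of $u$ is a solid quadric, and $u=U_K$.
\end{proof}

For the Monge-Amp\`ere equation we use two further results. The first is Caffarelli's theorem \cite{C1,C2} that an entire convex Alexandrov solution of $0<a\le\det(D^2v)\le b$ is strictly convex. The second is Pogorelov's interior Hessian estimate for $\det(D^2v)=1$ in a section; see \cite{G}.

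\begin{proof}[Proof of Theorem \ref{thm:MA}]
Put $Q=D^2q$. In either case a solution $v$ has $\nabla v=\nabla q$ on $K$. Its Monge-Amp\`ere measure is therefore
\begin{align}\label{meas}
\det(D^2v)=(\det Q)\chi_K+\chi_{\R^n\setminus K}.
\end{align}

\emph{The case $\det Q>1$, $v\le q$.} We first show that
\begin{align}\label{bounds}
C^{-1}I\le D^2v\le CI\quad\text{outside }K,
\end{align}
with $C$ depending only on $n$ and $Q$.

Let $x_0\in K$, and let $\ell$ be the tangent plane of $q$ at $x_0$. Then $0\le v-\ell\le q-\ell$, so the section $\{v-\ell<t\}$ contains $B_{c\sqrt t}(x_0)$. Since $\det(D^2v)\ge1$, its volume is at most $Ct^{n/2}$. Being convex, it lies in $B_{C\sqrt t}(x_0)$. Thus
\begin{align}\label{round}
c|x-x_0|^2\le(v-\ell)(x)\le C|x-x_0|^2\quad\text{in }\R^n.
\end{align}

Given $x_1\notin K$, let $x_0$ be a nearest point of $K$, and rescale so that $|x_1-x_0|=1$. The functions satisfying \eqref{round} and $1\le\det(D^2v)\le\det Q$ form, modulo translations and affine functions, a compact family. By Caffarelli's theorem they have a common modulus of strict convexity in $B_2(x_0)$. So a section of fixed height at $x_1$ lies in $B_{1/2}(x_1)$, where $\det(D^2v)=1$. It also contains a ball of fixed radius about $x_1$. Pogorelov's estimate gives \eqref{bounds}.

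Let $u=q-v$. Its gradient is continuous, vanishes on $K$, and has bounded derivatives outside $K$. Hence $u\in C^{1,1}(\R^n)$. On $\{M<Q\}$, consider the smooth convex function
\begin{align*}
F_0(M)=\frac{(\det Q)^{1/n}-\det(Q-M)^{1/n}}{(\det Q)^{1/n}-1}.
\end{align*}
Its gradient is positive definite, and the set $\mathcal B=\{0\le M<Q:F_0(M)\le1\}$ is compact. Choose a compact convex set $\mathcal N\subset\{M<Q\}$ which contains $\mathcal B$ in its interior and contains all values of $D^2u$ allowed by \eqref{bounds}. Define
\begin{align}\label{ext}
F(M)=\max_{N\in\mathcal N}\Big(F_0(N)+\tr\big(F_0'(N)(M-N)\big)\Big).
\end{align}
Then $F$ is convex, satisfies \eqref{ell}, and equals $F_0$ on $\mathcal N$. Since $F$ increases along rays of nonnegative matrices, $\{M\ge0:F(M)\le1\}=\mathcal B$. So $F$ is smooth near $\Sigma$, and \eqref{P} holds with
\begin{align*}
P(M)=\det(Q-M)-1.
\end{align*}

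The function $u$ is a global solution for $F$, and it is convex by Lemma \ref{lem:convex}. By Theorem \ref{thm:P}, $K$ is a solid quadric and $u$ is determined by $K$.

Conversely, let $K$ be a solid quadric, and let $u$ be the solution given by Theorem \ref{thm:P}. It is $C^2$ outside $K$, with $D^2u\in\Sigma$ there. Hence $v=q-u$ is uniformly convex and solves the problem.

\emph{The case $\det Q<1$, $v\ge q$.} By \eqref{meas} and Caffarelli's theorem, $v$ is strictly convex. Its Legendre transform $v^*$ is therefore $C^1$, and $v^*\le q^*$, with equality exactly on $\nabla q(K)$. Outside this set, $v^*$ is $C^2$ and $\det(D^2v^*)=1$. Since $\det(D^2q^*)>1$, the previous case applies to $v^*$. Conversely, the Legendre transform of a solution from the previous case solves \eqref{MA}. The map $\nabla q$ is an affine bijection, so it preserves solid quadrics. This completes the proof.
\end{proof}

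\section{Further discussions}

The results apply to concave equations of the kind considered in \cite[Section 3]{LL}. Let $\Gamma$ be an open convex set of symmetric matrices which is stable under adding nonnegative matrices. Let $f\in C^1(\Gamma)$ be concave, with positive definite gradient. Fix $Q\in\Gamma$ with $f(Q)<1$, and assume that
\begin{align}\label{B}
\mathcal B=\{M\ge0:f(Q+M)\le1\}\quad\text{is bounded}.
\end{align}
Consider convex functions $u\in C^1(\R^n)\cap C^2(\R^n\setminus K)$ satisfying
\begin{align}\label{f}
\begin{cases}
f(Q+D^2u)=1&\text{in }\R^n\setminus K,\\
u>0&\text{in }\R^n\setminus K,\\
u=0&\text{on }K,
\end{cases}
\end{align}
where $K\ne\R^n$ is closed and has nonempty interior.

\begin{coro}\label{cor}
The solutions of \eqref{f} for which $K$ is not a half space satisfy conclusions {\rm(i)} and {\rm(ii)} of Theorem \ref{thm:F}, with $\Sigma=\{A\ge0:f(Q+A)=1\}$ and with $\delta$ depending on $f$ and $Q$.

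In particular, let $1\le k\le n$, let the eigenvalues of $Q$ lie in the G\r{a}rding cone $\Gamma_k$, and let $\sigma_k(Q)<1$. For $f=\sigma_k^{1/k}$, problem \eqref{f} has a convex solution if and only if $K$ is a solid quadric, and this solution is unique.
\end{coro}

\begin{proof}
Put $F_0(M)=(f(Q+M)-f(Q))/(1-f(Q))$. Choose a compact convex set $\mathcal N\subset\Gamma-Q$ which contains $\mathcal B$ in its interior. Define $F$ by \eqref{ext}, with a minimum in place of the maximum. As in the proof of Theorem \ref{thm:MA}, $F$ satisfies our hypotheses, and the convex solutions of \eqref{f} are its convex global solutions with contact set $K$. Theorem \ref{thm:F} gives the first assertion.

For $f=\sigma_k^{1/k}$, let $t$ be the largest eigenvalue of $M\ge0$, with unit eigenvector $\xi$. Then
\begin{align*}
\sigma_k(Q+M)\ge\sigma_k(Q+t\,\xi\otimes\xi)=\sigma_k(Q)+t\,\xi^T\sigma_k'(Q)\xi.
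\end{align*}
Since $\sigma_k'(Q)>0$, condition \eqref{B} holds. Theorem \ref{thm:P} applies with $P(M)=\sigma_k(Q+M)-1$.
\end{proof}

\begin{rema}
The same conclusion holds for the Hessian quotients $f=(\sigma_k/\sigma_l)^{1/(k-l)}$, $1\le l<k\le n$, whenever \eqref{B} is satisfied. One takes $P(M)=\sigma_k(Q+M)-\sigma_l(Q+M)$.
\end{rema}

\begin{rema}
In Corollary \ref{cor} the convexity of $u$ is a hypothesis, whereas in Theorem \ref{thm:MA} the convexity of $|v-q|$ is part of what is proved. Theorem \ref{thm:MA} does not cover a singular matrix $D^2q$, for which the reduction to a uniformly elliptic equation fails.
\end{rema}

\section{Appendix}

We prove here the two estimates used in Section 2. The first says that a positive solution grows sublinearly in a cone strictly larger than a half space.

\begin{lemm}\label{lem:cone}
Let $\nu\perp\theta$ be unit vectors, let $0<\eta<1$, and put
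\begin{align*}
G=\{x\cdot\nu<0\}\cup\left\{x\ne0:\left|\frac{x}{|x|}-\theta\right|<\eta\right\}.
\end{align*}
If $h\ge0$ is of class $S$ in $G\cap B_{2R}$, then
\begin{align*}
h(R\theta)+h(-R\nu)\le C\left(\frac Rr\right)^{1-\beta}h(-r\nu)\quad\text{for }0<r\le R.
\end{align*}
Here $C$ and $\beta\in(0,1)$ depend only on $n,\lambda,\Lambda$ and $\eta$.
\end{lemm}

\begin{proof}
Put $\ell(x)=-x\cdot\nu$, $B_r^+=B_r\cap\{\ell>0\}$, and $a(r)=\inf_{B_r^+}h/\ell$. The Harnack inequality and the barrier of the Hopf lemma give
\begin{align*}
a(R)\ge cR^{-1}\big(h(R\theta)+h(-R\nu)\big).
\end{align*}

Let $r\le R$. Since $h(-r\nu/2)\ge a(r)r/2$, the Harnack inequality in $G$ gives $h\ge c\,a(r)r$ in $B_{\eta r/8}(r\theta/2)$. The function $\ell$ vanishes at the center of this ball. So in a concentric ball of radius $c'r$ we have
\begin{align*}
h-a(r)\ell\ge\frac c2\,a(r)r.
\end{align*}
The left hand side is nonnegative and of class $S$ in $B_r^+$. The Harnack inequality and the Hopf barrier now give $h-a(r)\ell\ge c''a(r)\ell$ in $B_{r/2}^+$. That is,
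\begin{align*}
a(r/2)\ge(1+c'')a(r).
\end{align*}
By iteration, $a(r)\ge c(R/r)^\beta a(R)$. Since $h(-r\nu)\ge ra(r)$, the lemma follows.
\end{proof}

The second estimate follows the approximation scheme of Caffarelli and Li \cite{CL}.

\begin{lemm}\label{lem:asy}
Let $C_0>0$ and $0<\delta_0\le1$. Let $u\in C^{1,1}(\bar B_R)$ satisfy \eqref{obs} in $B_R$, where $R\geq 16$, and suppose that
\begin{align*}
\sup_{B_r}u\le C_0r^2,\qquad |K\cap B_r|\le C_0r^{n-\delta_0}\qquad\text{for }1\le r\le R.
\end{align*}
Let $v$ solve $F(D^2v)=1$ in $B_R$ with $v=u$ on $\partial B_R$, and put $A_R=D^2v(0)$. Then $|A_R|\le C$ and
\begin{align*}
\sup_{B_r}|u-q_{A_R}|\le Cr^{2-\delta}\quad\text{for }1\le r\le\sqrt R.
\end{align*}
Here $\delta\in(0,1)$ depends only on $n,\lambda,\Lambda,\delta_0$, and $C$ depends also on $C_0$.
\end{lemm}

\begin{proof}
For $2\le t\le R$, let $v_t$ solve $F(D^2v_t)=1$ in $B_t$, with $v_t=u$ on $\partial B_t$. The Alexandrov-Bakelman-Pucci estimate gives
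\begin{align*}
|u-v_t|\le Ct\,|K\cap B_t|^{1/n}\le Ct^{2-\delta_0/n}.
\end{align*}
By the Evans-Krylov estimate, $|D^2v_t(0)|\le C$ and $[D^2v_t]_{C^\alpha(B_{t/2})}\le Ct^{-\alpha}$, with $\alpha$ universal.

Fix $\sigma\in(0,1/2)$ with $(1+\sigma)(2-\delta_0/n)<2$, and put $r_*=(R/2)^{1/(1+\sigma)}\ge\sqrt R$. For $1\le r\le r_*$, let $p_r$ be the second order Taylor polynomial of $v_t$ at $0$, where $t=2r^{1+\sigma}$. Then, for a suitable $\delta\in(0,1)$,
\begin{align*}
\sup_{B_r}|u-p_r|\le Ct^{2-\delta_0/n}+Cr^{2+\alpha}t^{-\alpha}\le Cr^{2-\delta}.
\end{align*}

Hence, for $r\le r'\le\min(2r,r_*)$, the coefficients of degree $i$ of $p_r-p_{r'}$ are at most $Cr^{2-i-\delta}$. We sum these bounds over dyadic scales. For $i=0,1$ we sum from $1$ to $r$, using that the coefficients of $p_1$ are bounded. For $i=2$ we sum from $r$ to $r_*$, using that $D^2p_{r_*}=A_R$. This gives $\sup_{B_r}|p_r-q_{A_R}|\le Cr^{2-\delta}$, and the lemma follows.
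\end{proof}

\end{document}
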